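# Fixed-point free actions of $\mathbb R^2$ on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compact manifold of dimension $n\ge4$ is shown to carry an action of $\mathbb R^2$ without fixed points. On even-dimensional spheres and balls the action is generated by commuting $C^{n-3}$ vector fields. In each finite differentiability class, we determine the connected Lie groups for which nonzero Euler characteristic forces a fixed point.

**Contents**

1. Introduction
2. Traps
3. Replacing the radial vector field
4. Zero sets of even index
5. Zero sets of odd index
6. Actions on compact manifolds

## 1 Introduction

A flow on a compact manifold of nonzero Euler characteristic has a fixed point. In 1964 Lima [10] proved that on surfaces the same is true of every continuous action of $\mathbb R^m$, and Plante [13] extended this to connected nilpotent Lie groups.

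Whether these theorems survive in higher dimensions is a basic case of the problem studied by Hirsch [7]: how do the structure of a Lie group and the topology of a manifold constrain the orbits and smoothness of actions? Hirsch [8] asks explicitly whether a connected nilpotent Lie group can act without fixed point on a compact manifold of nonzero Euler characteristic. We show that from dimension four on, the topology of the manifold gives no obstruction at all.

**Theorem 1.1.** *Let $M$ be a compact manifold of dimension $n\ge4$.*

**(a)** *$\mathbb R^2$ has a fixed-point free action on $M$ of class $C^r$, where $r=\lfloor n/2\rfloor-2$.*

**(b)** *Suppose $n$ is even, and either $\chi(M)$ is even or $\partial M\neq\varnothing$. Then $M$ carries two commuting $C^{n-3}$ vector fields, tangent to $\partial M$, with no common zero.*

For example, $\mathbf S^4$ and the closed ball $\mathbf D^4$ carry commuting $C^1$ vector fields without common zeros. The bound $n\ge4$ is sharp. A compact $3$-manifold with $\chi\ne0$ has a boundary component with $\chi\neq 0$, and Lima's theorem applies to that component.

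The main step is a local result: the zeros of a vector field can always be absorbed by a second field with compact support.

**Theorem 1.2.** *Let $O$ be a manifold without boundary, of even dimension $n\ge4$. Let $Z$ be a $C^{n-3}$ vector field on $O$ with compact zero set. Then there is a commuting pair $(X_1,X_2)$ without common zeros that equals $(0,Z)$ outside a compact set. It can be taken of class $C^{n-3}$ if the index of $Z$ is even, and of class $C^{n/2-2}$ if the index is odd.*

Theorem 1.1 also settles which groups obey the Poincaré–Hopf theorem.

**Theorem 1.3.** *Let $G$ be a connected Lie group and let $0\le r<\infty$. Every $C^r$ action of $G$ on a compact manifold of nonzero Euler characteristic has a fixed point iff $G$ is isomorphic to $\mathbb T^m$ or $\mathbb T^m\times\mathbb R$ for some $m\ge0$.*

The idea is as follows. In polar coordinates, the translations of the plane are built from the radial field $Y=\partial_s$ and the function $\kappa=1/s$. The only property of $(Y,\kappa)$ needed to make them commute is $Y\kappa=-\kappa^2$. We solve this equation with a nonsingular $Y$ that traps every trajectory coming from the origin. The simplest counterexample, on $\mathbf S^2\times\mathbf S^2$, is complete at the end of Section 3.

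### 1.1 Background

Earlier results for abelian groups point in the opposite direction. The closest is the following [2].

**Theorem (Bonatti).** *Let $X,Y$ be commuting analytic vector fields on a boundaryless manifold of dimension $\le4$. Then $Y$ has a zero in every compact, relatively open set of zeros of $X$ having nonzero index.*

By Theorem 1.2 this is false for $C^1$ fields in dimension four. In dimension three the $C^1$ statement is a conjecture, with partial results by Bonatti and Santiago [3] and by Alvarez, Bonatti and Santiago [1]. Molino and Turiel [12] bounded the least dimension of an orbit of a smooth $\mathbb R^m$-action. Hirsch and Weinstein [9] proved a fixed point theorem for analytic actions of supersoluble groups on surfaces.

Our constructions do not touch the three-dimensional conjecture and give no $C^\infty$ examples. We do not claim that the exponents above are optimal.

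Several tools have classical models. Trapping trajectories inside a flow box is due to Wilson [17], and a narrowing spiral tube already appears in Borsuk [4]. Obtaining finite smoothness from slowly shrinking wandering domains goes back to Denjoy; see Schweitzer [15], Harrison [5] and McSwiggen [11]. Flattening affine vector fields at the ends of an interval is also a familiar device; compare [13, 16].

### 1.2 Terminology

Manifolds are $C^\infty$ and connected unless otherwise indicated, and "smooth" means $C^\infty$. In Sections 3–5, $n=k+2$ with $k\ge2$ even.

A *commuting pair of class $C^r$* consists of $C^r$ vector fields $X_1,X_2$ whose local flows commute. For $r\ge1$ this means $[X_1,X_2]=0$. For $r=0$, uniqueness of trajectories is part of the definition. We write $X_\xi=\xi_1X_1+\xi_2X_2$ for $\xi\in\mathbb R^2$. On a compact manifold, a pair tangent to the boundary generates a $C^r$ action of $\mathbb R^2$, whose fixed points are the common zeros.

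The *index* of a vector field in an open set, where its zero set is compact, is its total Poincaré–Hopf index there. We use three standard facts; for the first two see [6, Chap. 5].

**(V1)** On a compact manifold $P$, possibly with corners, a field that is nonsingular on $\partial P$ and is tangent to the faces or points outward has index $\chi(P)$. If $\dim P$ is odd, then $\chi(\partial P)=2\chi(P)$.

**(V2)** A field of index zero on a connected boundaryless manifold can be made nonsingular by a change on a compact set, without loss of differentiability.

**(V3)** Let $\Lambda$ be the set of nonzero linear forms on $\mathbb R^2$. If a map $p$ into $\Lambda$ is constant along the trajectories of $Y$, then the fields $X_\xi=p(\xi)Y$ commute.

A *flow region* of a pair is an open set on which $X_\xi=p(\xi)Y$ with $p\in\Lambda$ constant. Its *index* is that of $Y$. Inside a flow region $Y$ can be changed at will on compact sets. So by (V2), the common zeros in a connected flow region of index zero can be removed.

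## 2 Traps

Let $k\ge2$, let $D\subset\mathbb R^k$ be the closed unit disk, and let $\Delta=2D\times[0,1]\subset\mathbb R^k\times\mathbb R$. The last coordinate is called $s$.

For $\mu>0$, let $\mathcal S^\mu$ be the set of smooth functions of $(t,y,\tau)\in\mathbb R\times D\times[0,\infty)$ with two properties:

- they vanish for $y$ in a neighborhood of $\partial D$;
- their partial derivatives of every order $\ge0$ are $O(\tau^{-\mu+\varepsilon})$ as $\tau\to\infty$, uniformly in $(t,y)$, for every $\varepsilon>0$.

The parameter $t$ is needed only in Section 5.

**Theorem 2.1.** *There are a $k$-torus $T\subset\operatorname{int}\Delta$ and a nonsingular $C^{k-1}$ vector field $W$ on $\mathbb R^{k+1}$, equal to $\partial_s$ outside a compact subset of $\operatorname{int}\Delta$, with the following properties.*

**(a)** *The trajectories of $W$ starting in $D\times\{0\}$ define a smooth proper embedding $\Phi\colon D\times[0,\infty)\to\Delta\setminus T$.*

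**(b)** *Let $\mu\in\{\frac12,1\}$. Let $E$ be a function in $\mathcal S^\mu$, or a vector field with components in $\mathcal S^\mu$. Transfer $E$ by $\mathrm{id}\times\Phi$ and extend it by zero. The result is $C^r$ on $\mathbb R\times\{s>0\}$ for every integer $r<\mu k$.*

**(c)** *$W$ is smooth off $T$ and restricts to a smooth field on $T$. There is a defining function $b$ for $T$ such that $Wb=O(|b|)$, and $Eb=O(|b|)$ for each vector field $E$ in (b).*

We call $(\Delta,W)$ a *trap*.

**Proof.** *The tube.* Choose a badly approximable vector $\omega\in\mathbb R^{k-1}$ (Schmidt [14, Chap. II]). This means that for some $c>0$,
$$\operatorname{dist}(l\omega,\mathbb Z^{k-1})\ge c\,l^{-1/(k-1)}\qquad(l=1,2,\dots).$$
Let $P=\mathbb T^{k-1}\times\{z\in\mathbb C:|z|<3\}$, with coordinates $\theta\in\mathbb T^{k-1}$ and $z=(1+b)e^{2\pi i\phi}$. Put $T=\{b=0\}$. The field $\Omega=\omega\cdot\partial_\theta+\partial_\phi$ is smooth and nonsingular on $P$. Set
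$$\alpha=\frac1k,\qquad \sigma=\frac{1+\alpha}{k},\qquad \nu=(k-1)\sigma,\qquad \rho(\tau)=\delta\tau^{-\sigma},$$
where $\delta>0$ is small. Note that $\alpha<\sigma$ and $\nu<1$.

For $y=(y',y_k)\in2D$ and $\tau\ge1$, define $\Phi(y,\tau)$ by
$$\theta=\tau\omega+\rho y',\qquad \phi=\tau,\qquad b=\tau^{-\alpha}+\rho y_k. \tag{1}$$
This is a local diffeomorphism. On its image $b$ is comparable to $\tau^{-\alpha}$, and $\partial b/\partial\tau<0$.

Suppose two distinct points have the same image. Their times are then $\tau$ and $\tau+l$ for an integer $l\ge1$. The first equation in (1) gives $c\,l^{-1/(k-1)}\le4\rho(\tau)$, so
$$l\ge(c/4\delta)^{k-1}\tau^\nu .$$
The third gives
$$4\rho(\tau)\ge\tau^{-\alpha}-(\tau+l)^{-\alpha}\ge c_1\tau^{-1-\alpha}\min(l,\tau),$$
where $c_1>0$ depends only on $k$. Hence $\min(l,\tau)\le(4\delta/c_1)\tau^\nu$. Since $\tau\ge\tau^\nu$, these inequalities are incompatible when $\delta$ is small. So $\Phi$ is an embedding, and it accumulates only on $T$.

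*The estimates.* On the tube, $\tau$ is a branch of $\phi$, and
$$y=\rho^{-1}(\theta-\tau\omega,\ b-\tau^{-\alpha}).$$
Thus $\partial_{\theta_i},\partial_\phi,\partial_b$ are combinations of $\partial_{y_i},\partial_\tau$ whose coefficients, with all their derivatives in $(y,\tau)$, are $O(\tau^\sigma)$. It follows that the derivatives of order $j$ in $(t,\theta,\phi,b)$ of a function in $\mathcal S^\mu$ are $O(\tau^{-\mu+j\sigma+\varepsilon})$.

If $j<\mu k$, then $j\le\mu(k-1)$, because $j/\mu$ is an integer. So $j\sigma\le\mu\nu<\mu$, and these derivatives tend to zero uniformly as $b\to0$. The extension by zero is smooth off $T$, and is therefore $C^r$ across $T$ for $r<\mu k$.

The components of $\Phi_*\partial_{y_i}$ and $\Phi_*\partial_\tau$ are bounded with all their derivatives in $(y,\tau)$. So the same conclusion holds for vector fields. Their $b$-components are $O(\tau^{-\sigma})=O(b)$. All of this is equally true with $2D$ in place of $D$.

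*The vector field.* Let $\eta(y)$ be a cutoff function, equal to $1$ near $D$ and supported in $\operatorname{int}2D$. The components of $\eta\,(\Phi_*\partial_\tau-\Omega)$ are $O(\tau^{-1})$ with all their derivatives. Fix $b_0\in(0,1)$ and put $P_0=\{b\le b_0\}$; for small $\delta$ the initial disk of the tube lies outside $P_0$. Then
$$W=\Omega+\eta\,(\Phi_*\partial_\tau-\Omega)$$
is $C^{k-1}$ near $P_0$. It is nonsingular, because $W\phi=1$ on the tube.

The part of the tube outside $\operatorname{int}P_0$ is a compact cylinder with one end on $\partial P_0$. Embed $P$ in $\operatorname{int}\Delta$, and prolong this cylinder backwards along an arc to the bottom face of $\Delta$. With a suitable orientation of the embedding of $P$, this extends $\Phi$ over $D\times[0,1]$ so that $\Phi(y,\tau)=(y,\tau)$ for small $\tau$.

Put $W=\Phi_*\partial_\tau$ near the prolonged cylinder, put $W=\partial_s$ near $\partial\Delta$ and outside $\Delta$, and extend $W$ smoothly over the rest. Its total index is zero. Its zeros lie in the connected open set
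$$\operatorname{int}\Delta\setminus\big(P_0\cup\Phi(D\times[0,\infty))\big),$$
so (V2) removes them. ∎

The following functions will be fed into traps.

**Example 2.2.** Let $m(y)$ be smooth on a compact domain, and let $\lambda(\tau)\ge0$ have bounded derivatives of all positive orders. Where $m>0$, put $R=\lambda(\tau)+e^{1/m(y)}$.

Each power of $1/m$ is $O(R^\varepsilon)$, so each derivative of $R$ is $O(R^{1+\varepsilon})$. Consequently:

- *Every derivative of $1/R$ is $O(R^{-1+\varepsilon})$ for every $\varepsilon>0$. In particular, $1/R$ extends smoothly by zero over $\{m\le0\}$.*

## 3 Replacing the radial vector field

Let $B$ be $\mathbf S^k$ or $\mathbf D^k$, with $k$ even. Let $L=B\times(0,4]$, with second coordinate $s$.

**Theorem 3.1.** *On $L$ there are a nonsingular vector field $Y$, tangent to $\partial B\times(0,4]$, and a function $\kappa\ge0$, both of class $C^{k-1}$, such that*
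$$Y\kappa=-\kappa^2, \tag{2}$$
*and such that $(Y,\kappa)=(\partial_s,1/s)$ for $s\le1$ and $(Y,\kappa)=(\partial_s,0)$ for $s\ge3$.*

**Proof.** We first find a smooth solution whose vector field has isolated zeros.

Since $k$ is even, (V1) and (V2) give a smooth field $Z_B$ on $B$, tangent to $\partial B$, whose only zeros are $\chi(B)$ interior sinks. Near each sink we take $Z_B=-y$ in local coordinates.

Choose a smooth function $\kappa_0(s)$ with negative derivative on $(0,2)$. Let it equal $1/s$ for $s\le1$, equal $e^{-1/(2-s)}$ just below $2$, and vanish for $s\ge2$. On $(0,2)$ put $f=-\kappa_0^2/\kappa_0'$. Just below $2$ we have $f=(2-s)^2\kappa_0$. So $f$ extends smoothly, with $f(2)=0$, with $f>0$ for $s>2$, and with $f=1$ for $s\ge3$.

Let $h(s)$ equal $1$ near $2$ and have support in $(1,3)$. Put
$$Y_0=f\partial_s+hZ_B .$$
Then $(Y_0,\kappa_0)$ satisfies (2). The zeros of $Y_0$ are the sinks in the level $s=2$.

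Let $U$ be a small round ball about such a zero. On the closed lower hemisphere of $\partial U$,
$$\langle Y_0,(y,s-2)\rangle=-|y|^2+(s-2)f(s)<0 .$$
So $Y_0$ enters $U$ transversally along a slightly larger disk. Identify that disk with $2D$, so that the closed lower hemisphere lies in $\operatorname{int}D$. A thin flow box over $2D$ lies in $U$. Replace it by a trap, rescaling time by a constant, and call the new field $Y$.

Keep $\kappa=\kappa_0$ outside $U$. Let $m$ be the restriction of $2-s$ to $D$. Where $m(y)>0$, give $\kappa$ the value
$$\big(\tau+e^{1/m(y)}\big)^{-1}$$
at the point reached from $y\in D$ in time $\tau\ge0$. Put $\kappa=0$ in the rest of $U$.

This function solves (2) along trajectories. It agrees with $\kappa_0$ near $D$, since both solve (2) with the same values on $D$. Near the rest of $\partial U$ both functions vanish. By Example 2.2 it belongs to $\mathcal S^1$ in the tube, so it is $C^{k-1}$ by Theorem 2.1(b).

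Now $\kappa$ vanishes near the center of $U$, where $Y=-y+f\partial_s$. Adding a small bump function to $f$ there removes the zero and preserves (2). Do this at each zero. ∎

**Lemma 3.2.** *Let $J$ be a $1$-manifold, let $p\colon J\to\Lambda$ be smooth, and let $Q_\xi$ be smooth vector fields on $J$ depending linearly on $\xi$. Suppose the fields $p(\xi)\partial_s+s^{-1}Q_\xi$ commute on $J\times(0,1]$. Then*
$$X_\xi=p(\xi)Y+\kappa\,Q_\xi \tag{3}$$
*defines a commuting pair of class $C^{k-1}$ on $J\times L$ without common zeros.*

**Proof.** Write $p=(p_1,p_2)$. By (2),
$$[X_1,X_2]=\kappa\,(Q_1p_2-Q_2p_1)\,Y+\kappa^2\big([Q_1,Q_2]-p_1Q_2+p_2Q_1\big).$$
The two expressions in parentheses do not involve $(Y,\kappa)$. The hypothesis, which is the case $(Y,\kappa)=(\partial_s,1/s)$, says that they vanish. There is no common zero because $p\ne0$ and $Y\ne0$. ∎

Near $s=4$ the pair (3) is $p(\xi)\partial_s$. It therefore extends to the *double* along $s=4$: on the second copy, use the fields $-X_\xi$.

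**Example 3.3.** Let $(s,t)$ be polar coordinates in the plane and let $J$ be the circle. The lemma applies to the translation fields, and gives
$$X_1=\cos t\;Y-\kappa\sin t\;\partial_t,\qquad X_2=\sin t\;Y+\kappa\cos t\;\partial_t .$$
For $s\le1$ these are still translations, so they extend over $s=0$. Doubling shows:

- *For even $k\ge2$, $\mathbf S^2\times\mathbf S^k$ carries two commuting $C^{k-1}$ vector fields without common zeros, although its Euler characteristic is $4$.*

## 4 Zero sets of even index

To transplant Example 3.3 we need a version in which one of the fields has compact support.

Fix an odd diffeomorphism $u\colon(-1,1)\to\mathbb R$ with $u(t)=\exp\exp\frac1{1-t}$ near $1$. There
$$u\,\partial_u=(1-t)^2e^{-1/(1-t)}\,\partial_t ,$$
and $1/u$ is flat at $1$. Hence *$\partial_u$ and $u\,\partial_u$ extend by zero to smooth fields on the whole $t$-axis.*

### 4.1 Blocks

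Let $\Sigma_j$ be the $2$-sphere with $j\ge1$ open disks removed.

**Theorem 4.1.** *$\Sigma_j\times B$ carries a commuting pair of class $C^{k-1}$, tangent to all faces and without common zeros, such that $X_1=0$ near $\partial\Sigma_j\times B$.*

We call this a *block*.

**Proof.** Let $e_1,\dots,e_j\in\mathbb C=\mathbb R^2$ be the $j$-th roots of unity in cyclic order, and put $e_i'=\sqrt{-1}\,e_i$. Choose a curve $\gamma_i(u)$, $u\in\mathbb R$, that meets each ray of the open sector from $e_i$ to $e_{i+1}$ once and transversally, with
$$\gamma_i(u)=|u|e_i+e_i'\quad(u\ll0),\qquad \gamma_i(u)=ue_{i+1}-e_{i+1}'\quad(u\gg0).$$
These curves bound a closed star-shaped region. Far from the origin it consists of half-strips $\{xe_i+ye_i':x\gg0,\ |y|\le1\}$.

In each half-strip write $x=u(t)$, and prolong the strip to $t\le2$. This gives a compact $2j$-gon $C$. The translation fields extend smoothly to $C$ without common zeros. In the $i$-th strip, for $t\ge1$, we have $X_{e_i}=0$ and $X_{e_i'}=\partial_y$.

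In the $i$-th sector use the coordinates $(t,s)\mapsto s\gamma_i(u(t))$. Write $\xi=p(\xi)\gamma_i+q(\xi)\,d\gamma_i/du$. The translation field $\xi$ is then
$$p(\xi)\partial_s+s^{-1}Q_\xi,\qquad Q_\xi=q(\xi)\partial_u .$$
For large $|u|$, $p$ is constant and $q$ is affine in $u$. So $p$ and $Q_\xi$ extend smoothly to $J=[-2,2]$, with $p$ locally constant and $Q_\xi=0$ for $|t|\ge1$.

These coordinates extend to identify $J\times(\frac12,1]$ with a collar of a side of $C$. Indeed, they are related to the strip coordinates by $x=s|u|$ and $y=\pm s$, and multiplication of $u$ by $s$ is the time $\log s$ map of the smooth field $u\partial_u$.

Along each of the $j$ collars, attach $J\times B\times(\frac12,4]$ to $C\times B$, with the pair (3). Call the result a *half block*. Its double along $s=4$ is $\Sigma_j\times B$.

The part $|t|\ge1$ of the double is a collar of $\partial\Sigma_j\times B$. On its $i$-th component $X_{e_i}=0$, while $Y_i=X_{e_i'}$ is nonsingular and tangent to the levels of $|t|$. So $X_\xi=p^i(\xi)Y_i$ there, for a constant $p^i\in\Lambda$. By (V3) we may replace $p^i$ by a path in $\Lambda$, parametrized by $|t|$, that equals $p^i$ near $1$ and equals $\xi\mapsto\xi_2$ near $2$. ∎

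### 4.2 Moving index between flow regions

A block may separate the manifold in which it is placed. The next lemma deals with this.

**Lemma 4.2.** *Suppose a commuting pair has the form $p_t(\xi)\,\partial/\partial x_1$ on a box $J\times\mathbb R^{k+1}$. Here $J$ is an open interval with coordinate $t$, and $p\colon J\to\Lambda$ is locally constant off a compact subinterval $J_0$. Suppose the two components of $(J\setminus J_0)\times\mathbb R^{k+1}$ lie in disjoint connected flow regions.*

*Given $d\in\mathbb Z$, the pair and the regions can be changed on a compact subset of the box so that the regions remain connected, their indices change by $d$ and $-d$, and no common zeros are created outside them.*

**Proof.** Attach $|d|$ unknotted $1$-handles to one side of a hyperplane $\{t=\mathrm{const}\}$. Both sides remain connected. Since $k$ is even, their Euler characteristics change by $-|d|$ and $|d|$.

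Alter $t$ on a compact set to a function $t'$ that has no critical values in $J_0$, and whose levels over $J_0$ are parallel copies of the new hypersurface. These levels are connected and of odd dimension. By (V1) and (V2), $\partial/\partial x_1$ extends from the complement of a compact set to a nonsingular field tangent to them. Extend it further, arbitrarily, to a field $Y'$ on the box.

By (V1), the indices of $Y'$ on the two sides are the changes in Euler characteristic. Use the pair $p_{t'}(\xi)Y'$, and attach the handles on the side dictated by the sign of $d$. ∎

**Proof of Theorem 1.2 for even index.** The blocks $\Sigma_1\times\mathbf S^k$ and $\Sigma_3\times\mathbf S^k$ have Euler characteristics $2$ and $-2$. Both embed in $\mathbb R^2\times\mathbf S^k$, hence in $\mathbb R^n$. Place disjoint copies of them in $O$, with Euler characteristics adding up to the index of $Z$.

Extend $X_1$ by zero. Extend $X_2$ so that it equals $Z$ off a compact set. The components of the complement of the blocks are flow regions, and by (V1) their indices add up to zero.

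Any two boundary components of $\Sigma_3\times\mathbf S^k$ are joined by a box as in Lemma 4.2: take the product of $(-2,2)$ with a small flow box in $B\times(3,4)$. So we can make the index of every one of these flow regions zero. Then (V2) removes all common zeros. ∎

## 5 Zero sets of odd index

For odd index we use a half block, closed off by a ball. This creates an arc of common zeros, which the following lemma will remove.

**Lemma 5.1.** *Let $J$ be an open interval and $U\subset\mathbb R^{k+1}$ an open ball about $0$. On $J\times U$ let*
$$Y^*=-x+\beta(x)\partial_t,$$
*where $\beta$ is smooth with compact support and $\beta(0)>0$. Let $a(t)$ be smooth and locally constant off a compact subinterval. Then $(aY^*,Y^*)$ can be changed on a compact set into a commuting pair $(X,Y)$ of class $C^{k/2-1}$ without common zeros.*

**Proof.** The pair fails to commute because $Y^*$ crosses the levels of $t$. We move this crossing into a flow tube whose two ends are trapped, and correct it there.

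*Step 1: a handle between two traps.* Let $N$ be the closed ball of radius $2$ in $\mathbb R\times\mathbb R^k$, with coordinates $(w,y)$. Let $N_0=\{|w|<1,\ |y|<1\}$. Put
$$h_\tau(w,y)=4w^2-|y|^2+c(\tau)\zeta(w,y).$$
Here $\zeta\ge0$ is a radial bump function, supported in $N_0$ and equal to $1$ near $0$. The function $c$ is smooth, odd and nondecreasing, with $c'(0)>0$, and is constant for $\tau\ge1$. Take $c$ so small that $0$ is the only critical point of each $h_\tau$.

The zero set of $h_{-1}$ consists of two disks, which cut off two caps where $h_{-1}>0$. The zero set of $h_1$ is an annulus $\mathbf S^{k-1}\times[0,1]$ surrounding a core where $h_1>0$. Bend $N$ into a U in the first case, and into a thickened dome in the second. This gives embeddings
$$\iota_\pm\colon N\to(-1,1)\times\operatorname{int}D$$
whose first coordinates $t\circ\iota_\pm$ have the same signs as $h_{\pm1}$. By uniqueness of collars, we may assume that $t\circ\iota_\pm=h_{\pm1}$ near the zero sets.

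Take two copies of $[-1,1]\times\Delta$, with the fields $W$ and $-W$. Attach $N\times[-2,2]$ to their faces $s=0$, using $\iota_+$ at $\tau=2$ for the first copy and $\iota_-$ at $\tau=-2$ for the second. The result $A$ is an $n$-ball with corners. The fields $W,\partial_\tau,-W$ fit together to a nonsingular field $Y'$, whose flow embeds $N\times\mathbb R$ in $A$.

Define $t'$ on $A$ to be $t$ on the two boxes, $h_\tau$ for $|\tau|\le1$, and a convex combination of $h_{\pm1}$ and $t\circ\iota_\pm$ in between. Then:

- $0$ is a regular value of $t'$, and of its restrictions to the faces of $A$.
- On $N\times\mathbb R$, the function $t'$ has the sign of $h_\tau$, and equals $h_\tau$ wherever either is small.
- Near $\{t'=0\}$ we have $Y't'=0$, except on $K=\operatorname{supp}\zeta\times[-1,1]$.

On the handle, the component of $Y'$ tangent to $\{t'=0\}$ is the gradient of $\tau$ on that hypersurface. It vanishes only at $w=0$, $y=0$, $\tau=0$. Near this point the hypersurface is $c(\tau)=|y|^2-4w^2$, so the zero has index $-1$.

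*Step 2: insertion.* Identify $J$ with $\mathbb R$. Embed $A$, slightly enlarged, in $J\times U$. Extend $t'$ so that it equals $t$ off a compact set and has $0$ as a regular value.

By adding thin tubes along arcs, first to the positive side and then to the negative side, arrange that both sets $\{\pm t'>0\}\setminus A$ are connected. Put $L'=\{t'=0\}$. Then $L'\setminus A$ is connected too, because the complement of $A$ is simply connected.

The manifold $L'$ has odd dimension and the same end as $U$. By (V1), every field on it that equals $-x$ off a compact set has index $-1$. This is exactly the index found in Step 1. So by (V2), $Y'$ extends over $L'\setminus A$ as a nonsingular tangent field, equal to $-x$ off a compact set.

Extend it tangentially to the nearby levels. For small $\varepsilon>0$, the field $Y'$ is now nonsingular on $A\cup\{|t'|\le2\varepsilon\}$, and $Y't'=0$ on $\{|t'|\le2\varepsilon\}\setminus K$. The sets
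$$O_\pm=\{\pm t'>\varepsilon\}\setminus A$$
are connected.

Nothing so far depends on $a$ or $\beta$. We may therefore choose the identification of $J$ with $\mathbb R$ so that $a$ is locally constant for $|t|\ge\varepsilon$. Extend $Y'$ over $J\times U$ so that it equals $Y^*$ off a compact set. By (V3), the fields $a(t')Y'$ and $Y'$ commute outside $K$.

Subtracting a constant multiple of the second field from the first, we may assume that $a(t)=0$ for $t\ge\varepsilon$.

*Step 3: correction.* On $N\times\mathbb R$ write $a$ for $a(t')=a(h_\tau)$. This function vanishes near $\{|w|=1,\ |y|\le1\}$. Use the coordinate $u=u(w)$ from Section 4. On $N_0\times\mathbb R$ put
$$I=\int_{-\infty}^u a\,du,\qquad \lambda=(1+\tau^2)^{1/4},\qquad \ell=\delta\big(\lambda+e^{1/(1-|y|^2)}\big),$$
$$g=\delta\lambda'\,(ua-I)-\ell\,\partial_\tau I .$$

The function $g$ is independent of $w$ near $w=\pm1$. Also $\partial_\tau I$ vanishes for $|\tau|\ge1$ and for $|y|$ near $1$. So $g$ extends smoothly a little beyond $\overline N_0\times\mathbb R$: use its first term for $|y|\ge1$, and extend constantly in $w$. Multiply it by a cutoff function of $(w,y)$, equal to $1$ on $N_0$ and supported in $\operatorname{int}N$. For small $\delta>0$ we have $|g|<\frac12$.

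By Example 2.2, the fields $\ell^{-1}\partial_u$ and $\ell^{-1}u\partial_u$ extend smoothly by zero to $N\times\mathbb R$. Define
$$Y=\frac1{1+g}\Big(\partial_\tau-\frac{\delta\lambda'}{\ell}\,u\partial_u\Big),\qquad X=aY+\frac1\ell\,\partial_u . \tag{4}$$
The field $Y$ is nonsingular.

On $N_0\times\mathbb R$ put $F_1=\ell u$ and $F_2=\tau-\ell I$. Direct substitution gives
$$XF_1=YF_2=1,\qquad XF_2=YF_1=0,\qquad Xy=Yy=0 .$$
So $X$ and $Y$ are coordinate fields for the local coordinates $(F_1,F_2,y)$, and they commute. In the rest of $N\times\mathbb R$ we have $X=aY$ and $Ya=0$. Hence they commute throughout $N\times\mathbb R$.

Outside $N\times\mathbb R$ keep $(X,Y)=(a(t')Y',Y')$. At each end of the tube, $\lambda'$, $1/\ell$ and $g$ satisfy the estimates defining $\mathcal S^{1/2}$. The corrections $Y-Y'$ and $X-aY'$ therefore have components in $\mathcal S^{1/2}$ after transfer by $\iota_\pm$. By Theorem 2.1(b), $X$ and $Y$ are of class $C^{k/2-1}$. If $k\ge4$, they commute everywhere by continuity of the bracket.

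Suppose $k=2$. The fields are continuous, and they are $C^1$ off the two hypersurfaces $[-1,1]\times T$. They restrict to smooth fields on these hypersurfaces. By Theorem 2.1(c) and Gronwall's inequality, no trajectory enters or leaves the hypersurfaces. So trajectories are unique and the local flows are continuous. The flows commute on the dense invariant complement of the hypersurfaces, hence everywhere.

*Step 4: removing the zeros.* All zeros of $Y$ lie in the connected flow regions $O_\pm$. Their indices add up to zero, because $Y$ agrees off a compact set with the nonsingular field $Y^*$. Apply Lemma 4.2 in a box across $L'\setminus A$ to make both indices zero, and then apply (V2). ∎

**Proof of Theorem 1.2 for odd index.** Take the half block with $j=1$ and $B=\mathbf S^k$. Let $\gamma_1$ be the boundary of the half-strip $\{x\ge-1,\ |y|\le1\}$, with its two corners rounded convexly. The path $p=(p_1,p_2)$ then runs from $(0,1)$ through the second quadrant to $(-1,0)$. It rests there for an interval, and continues through the third quadrant to $(0,-1)$.

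Attach $J\times\mathbf D^{k+1}$ along $s=4$. The result $H$ is an $n$-ball, whose boundary is $\{|t|=2\}$. Extend $Y$ over $\mathbf D^{k+1}$ with a single zero, near which $Y=-x$, and use the pair $p(\xi)Y$ there. By (V3) we may multiply this pair by a positive function, equal to $1$ near the boundary of $J\times\mathbf D^{k+1}$. So we may assume that $|p_1|+|p_2|=1$ near $J\times\{0\}$.

Now replace $Y$ near $J\times\{0\}$ by $Y^*=Y+\beta(x)\partial_t$, where $\beta\ge0$ has small support and $\beta(0)>0$. The resulting fields have no common zeros, and $X_1=0$ near $\partial H$. They commute except in two boxes $J_i\times U$, one for each quadrant traversed by $p$. In each box $p$ moves along a line missing the origin. So after a change of basis in $\mathbb R^2$, the pair there has the form $(a(t)Y^*,Y^*)$. Two applications of Lemma 5.1 give a commuting pair on $H$ without common zeros, unchanged near $\partial H$.

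We claim that $X_2$ has odd index in $H$. It has no zeros in $C\times\mathbf S^k$. The rest of $H$ is the product of $J$ with a ball bounded by $s=1$. Identify that ball with $\{|x|\le1\}$, so that $\partial_s=-x$ on its boundary. On the boundary of the product:

- Where $t=\pm2$, we have $X_2=\mp Y^*$.
- Where $|x|=1$, we have $X_2=-p_2x+Q_2$. On the interval where $p_2=0$, the field $Q_2$ is a negative multiple of $\partial_t$.

Deform $\beta$ linearly to $1-|x|^2$, and then $Y$ to $-x$. Next deform the term $\kappa Q_2$ to $-\partial_t$, and finally $p_2$ to $-t$, after first doubling $p_2$ so that its end values are $\mp2$ before the term $-\partial_t$ is introduced. No zero appears on the boundary. So the index of $X_2$ equals that of
$$t\,x-\big(1+t(1-|x|^2)\big)\partial_t .$$
This field has a single zero, at $t=-1$, $x=0$, and the zero is nondegenerate. The claim follows.

Place $H$ in $O$. Extend $X_1$ by zero, and extend $X_2$ so that it equals $Z$ off a compact set. Then $O\setminus H$ is a connected flow region of even index, and the case already proved applies to it. Since $k/2-1=n/2-2$, the proof is complete. ∎

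## 6 Actions on compact manifolds

### 6.1 Actions of $\mathbb R^2$

**Proof of Theorem 1.1.** *Even dimensions.* The boundary of $M$ is closed and of odd dimension, so it has a nonsingular tangent field. Extend this to a field $Z$ on $M$, which has index $\chi(M)$. Theorem 1.2, applied to the interior of $M$, proves (a). It also proves (b) when $\chi(M)$ is even.

Suppose $\chi(M)$ is odd and $\partial M\neq\varnothing$. Embed the block $\Sigma_1\times\mathbf D^k$ as a tubular neighborhood of a small $k$-disk with boundary in $\partial M$. Let $M'$ be the closure of its complement. Then $M'$ is connected and $\chi(M')=\chi(M)-1$.

Each component of $M'\cap\partial M$ has odd dimension, and its boundary is empty or $\mathbf S^1\times\mathbf S^{k-1}$. By (V1) and (V2), $X_2$ extends over these components as a nonsingular tangent field. Extend it over $M'$, and put $X_1=0$ there. The interior of $M'$ is a flow region of even index, so Theorem 1.2 finishes the proof of (b).

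*Odd dimensions.* If $\partial M=\varnothing$, there is a nonsingular flow. Otherwise let $\partial_0,\dots,\partial_m$ be the components of $\partial M$. Choose disjoint arcs in $M$, meeting $\partial M$ transversally at their endpoints only, such that the $i$-th arc joins $\partial_i$ to $\partial_0$ for $0\le i\le m$. Put
$$d_i=\chi(\partial_i)\quad(i\ge1),\qquad d_0=\tfrac12\Big(\chi(\partial_0)-\sum_{i\ge1}d_i\Big).$$
Since $\chi(\partial M)=2\chi(M)$, the number $d_0$ is an integer and $\sum d_i=\chi(M)$.

Theorem 1.2 gives a commuting pair on $\mathbf D^{n-1}$, of class $C^{\lfloor n/2\rfloor-2}$ and without common zeros, such that $X_1=0$ near the boundary and $X_2$ has index $d_i$. Put this pair on every slice of a tubular neighborhood $\mathbf D^{n-1}\times[0,1]$ of the $i$-th arc.

On each component of $\partial M$, the indices in the end disks add up to the Euler characteristic. So $X_2$ extends over the rest of $\partial M$ as a nonsingular tangent field. Extend it over $M$, and extend $X_1$ by zero. The complement of the tubes in the interior of $M$ is then a connected flow region, of some index $d$.

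To compute $d$, add to $X_2$ a small field that points outward along $\partial M$ and equals $\varepsilon(2s-1)\partial_s$ in the tubes, where $s\in[0,1]$. The $i$-th tube then has index $d_i$. By (V1), $\chi(M)=d+\sum d_i$, so $d=0$. Now (V2) removes the remaining common zeros. ∎

### 6.2 Other Lie groups

**Proof of Theorem 1.3.** Let $\mathbb T^m\times\mathbb R$ act continuously on a compact manifold with $\chi\ne0$. Let $v$ generate a dense one-parameter subgroup of $\mathbb T^m$. By Lefschetz's theorem, the one-parameter subgroup $G_i$ generated by $(v,1/i)$ has a fixed point $x_i$. Pass to a subsequence with $x_i\to x$.

The times at which a dense one-parameter subgroup of $\mathbb T^m$ visits a given nonempty open set have bounded gaps. Hence every element of $\mathbb T^m\times\mathbb R$ is a limit of elements $g_i\in G_i$, and so it fixes $x$. This also covers the quotient group $\mathbb T^m$.

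For every other $G$ we exhibit a fixed-point free action.

*$G$ is not solvable.* Its Lie algebra $\mathfrak g$ has a simple quotient $\mathfrak s$. The adjoint action on the complex projective space of $\mathfrak s\otimes\mathbb C$ has no fixed point, because a semisimple algebra has no one-dimensional ideal.

*$G$ is solvable but not nilpotent.* Let $\mathfrak q$ be a nonnilpotent quotient of $\mathfrak g$ of least dimension, and let $\mathfrak m$ be a minimal ideal of $\mathfrak q$. Then $\mathfrak m$ is abelian and $\mathfrak q/\mathfrak m$ is nilpotent. So a Cartan subalgebra $\mathfrak h$ maps onto $\mathfrak q/\mathfrak m$. The intersection $\mathfrak h\cap\mathfrak m$ is an ideal, and it is zero because $\mathfrak h\ne\mathfrak q$. Thus $\mathfrak q=\mathfrak m\rtimes\mathfrak h$.

By Lie's theorem, $\mathfrak m$ is $\mathbb R$ or $\mathbb C$, and $\mathfrak h$ acts on it by a character. The character is nonzero, and it is nonreal in the second case. Therefore the universal cover of $G$ maps onto the affine group $\mathrm{Aff}_+(\mathbb R)$, or onto a group $\mathbb C\rtimes S$ with $S\subset\mathbb C^*$ connected and not contained in $\mathbb R$. These groups have trivial center, so the homomorphism descends to $G$.

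The group $\mathrm{Aff}_+(\mathbb R)$ acts smoothly on $\mathbf S^2$ without fixed points [13, 16]. The group $\mathbb C\rtimes S$ acts without fixed points on the sphere of rays in $\mathbb C\times\mathbb R$, as in [9].

*$G$ is nilpotent.* Its maximal torus $K$ is central, and $G/K$ is simply connected. If $\dim G/K\le1$, then $G$ is one of the groups listed in the theorem. Otherwise $G/K$ maps onto $\mathbb R^2$. By Theorem 1.1(b), $G$ then has a fixed-point free $C^r$ action on $\mathbf S^n$ for every even $n\ge r+3$. ∎
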